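\documentclass{amsart}
\usepackage{amsmath,amssymb,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newcommand{\wt}{\mathrm{wt}}

\begin{document}
\title{Counting Permutations That Avoid Three Layers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the permutations avoiding a layered pattern with three layers are counted by a P-recursive sequence if and only if the middle layer has size one. More generally, if $1$, $d\cdots21$, $1$ are consecutive summands of a pattern and $d\geq2$, then the number of avoiders falls short of its exponential order by more than any power of $n$. It follows that signed permutations avoiding one pattern need not be P-recursive either. We also show that signed and ordinary permutations avoiding $1\oplus d\cdots21\oplus1$ have the same growth rate. The proofs cut arc diagrams in two and reassemble unrelated halves.
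\end{abstract}
\maketitle

\section{Introduction}\label{sec:intro}
Let $S_n(\pi)$ be the set of permutations of length $n$ having no subsequence in the same relative order as the pattern $\pi$. Let $B_n(\pi)$ be the set of signed permutations of rank $n$ that avoid $\pi$ when read as permutations of $\{-n,\ldots,-1,1,\ldots,n\}$. Equivalently, these are the members of $S_{2n}(\pi)$ whose plot is fixed by a half-turn. The \textit{growth rate} $L(\pi)=\lim|S_n(\pi)|^{1/n}$ exists and is finite \cite{Arr,MT}. A basic question about these numbers is whether they have a formula. One standard way to make it precise is to ask whether they are \textit{P-recursive}, that is, whether they satisfy a nontrivial linear recurrence with polynomial coefficients.

Write $\sigma\oplus\tau$ for the permutation obtained by placing $\tau$ above and to the right of $\sigma$, and $\sigma\ominus\tau$ for the \textit{skew sum}, in which it is placed below and to the right. Put $\iota_k=12\cdots k$ and $\delta_k=k\cdots21$. A pattern $\delta_{a_1}\oplus\cdots\oplus\delta_{a_m}$ is \textit{layered}, and these summands are its \textit{layers}. Backelin, West and Xin \cite{BWX} proved that
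\begin{equation}\label{eq:bwx}
|S_n(\delta_a\oplus\sigma)|=|S_n(\iota_a\oplus\sigma)|,
\end{equation}
and by symmetry the same holds at the other end. So a layered pattern whose interior layers all have size one is counted like $\iota_k$, and Gessel \cite{Ges} showed that $|S_n(\iota_k)|$ is P-recursive.

The signed theory begins in the same way. Gao and H\"anni \cite{GH} proved that $|B_n(2143)|=|B_n(1234)|$, a number that Egge \cite{Egge} had expressed as $\sum_j\binom nj^2C_j$ with $C_j$ the Catalan numbers. They asked for generating functions, and for extensions to $21354$ and beyond. The interior layers of all their patterns have size one. Our subject is what happens when an interior layer is larger.

Noonan and Zeilberger \cite{NZ} conjectured that avoiding any finite set of patterns gives a P-recursive sequence. Garrabrant and Pak \cite{GP} refuted this with a large set of patterns of length 80, and Zinn-Justin \cite{ZJ} recently gave a far smaller counterexample, still with several patterns. Zeilberger conjectured that $1324=1\oplus\delta_2\oplus1$ is already a counterexample, and asked for a characterization of the P-recursive cases \cite{EV}. Series analysis predicts a factor $\exp(-c\sqrt n)$ in $|S_n(1324)|$ \cite{CGZ}, and stretched exponential factors for several patterns of length five \cite{CCGI,Ulf}. Rigorous work on the patterns $1\oplus\delta_d\oplus1$ has concentrated on bounding their growth rates, none of which is known for $d\geq2$; see \cite{BBEP,Nor} for $d=2$ and \cite{Bona26} for general $d$. Our main result applies to all of them without determining the growth rate.

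\begin{theorem}\label{thm:main}
Let $d\geq2$, let $\alpha$ and $\beta$ be arbitrary, possibly empty, permutations, and let $\pi=\alpha\oplus1\oplus\delta_d\oplus1\oplus\beta$. There is a constant $c>0$ such that
\begin{equation}\label{eq:main}
|S_n(\pi)|\leq L(\pi)^n\,n^{-c\log\log n}
\end{equation}
for all large $n$. The sequence $|S_n(\pi)|$ is not P-recursive.
\end{theorem}

Combining this with \eqref{eq:bwx} and Gessel's theorem answers Zeilberger's question for three layers.

\begin{corollary}\label{cor:main}
For $a,d,b\geq1$, the sequence $|S_n(\delta_a\oplus\delta_d\oplus\delta_b)|$ is P-recursive if and only if $d=1$.
\end{corollary}

The same combination settles every layered pattern of length at most five. It also shows that almost no long layered pattern is P-recursive, since almost all of them have three consecutive layers of sizes $1,2,1$.

For signed permutations, Woo asked when the growth rate agrees with the ordinary one, and Troyka \cite{Tro} showed that it does for monotone patterns. We prove the following.

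\begin{theorem}\label{thm:signed}
Let $d\geq2$.
\begin{enumerate}
\item For $\pi=1\oplus\delta_d\oplus1$ we have $|S_n(\pi)|\leq|B_n(\pi)|\leq L(\pi)^ne^{O(\sqrt n)}$. In particular $|B_n(\pi)|^{1/n}\to L(\pi)$.
\item For $\pi=1\oplus\delta_d\oplus1\oplus\delta_d\oplus1$, the sequence $|B_n(\pi)|$ is not P-recursive.
\end{enumerate}
\end{theorem}

We start from the staircase decomposition that Bevan, Brignall, Elvey Price and Pantone \cite{BBEP} introduced for $1324$, and redraw it as a family of arcs on a line. Cutting the line leaves two halves with equally many loose ends in each cell of the staircase. We show that halves from many unrelated diagrams can be reassembled into one avoider, and that the equality of the numbers of loose ends is an unlikely coincidence.

Two obstacles have to be overcome. Arcs joining unrelated halves may create the pattern, and in Section~\ref{sec:arcs} we prevent this by coloring the loose ends and joining each color with its own offset. The coincidence is also unlikely only if the cut meets many arcs in many cells at once, and Section~\ref{sec:proof} finds such a cut. Section~\ref{sec:signed} treats signed permutations. We do not reach the predicted stretched exponential, nor all layered patterns; Section~\ref{sec:open} describes what is left.

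\section{Arc diagrams for $1\oplus\delta_d\oplus1$ avoiding permutations}\label{sec:arcs}
Fix $d\geq2$ and, unless stated otherwise, put
\[\pi=1\oplus\delta_d\oplus1,\qquad \mu=L(\pi),\qquad y=\mu^{-1/2}.\]
Skew sums of avoiders of $\pi$ are avoiders, so Fekete's lemma gives $|S_n(\pi)|\leq\mu^n$. Since $\pi$ contains $132$, we have $\mu\geq4$. The letters $c$ and $C$ denote positive constants that depend only on the pattern and may change from line to line.

\begin{definition}
A \textit{diagram} is a finite collection of arcs and marks on the real line. An \textit{arc} is an interval $p=[l(p),r(p)]$ together with an integer, its \textit{level}. If the level is $i$, then $l(p)$ is said to lie on \textit{track} $i$ and $r(p)$ on track $i-1$. A \textit{mark} is a point together with a track and a \textit{color} in $\{1,\ldots,d-1\}$. Endpoints and marks are called \textit{sites}, and they must be distinct. A diagram is \textit{closed} if it has no marks.

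The \textit{array} of a diagram records the order of the sites within each track, the pairs of sites that form arcs, and the colors. It forgets how different tracks interleave. An array with $m$ sites has \textit{weight} $y^m$, and $\wt$ denotes the total weight of a set of arrays.
\end{definition}

\begin{definition}
A \textit{$j$-crossing on track $i$} is a sequence of arcs $p_1,\ldots,p_j$ whose levels lie in $\{i,i+1\}$ and weakly decrease, and for which
\[l(p_1)<\cdots<l(p_j)<r(p_1)<\cdots<r(p_j).\]
Its \textit{window} is the interval $(l(p_j),r(p_1))$. A diagram is \textit{admissible} if it has no $d$-crossing and, for $1\leq j<d$, no window of a $j$-crossing on a track $i$ contains $d-j$ marks of track $i$ whose colors strictly increase from left to right. An array is admissible if it has an admissible diagram.
\end{definition}

Admissibility is preserved by deleting marks, by shifting all levels and tracks, and by \textit{concatenation}, that is, placing one diagram to the right of another.

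A closed diagram determines a permutation whose points are the arcs. Each arc has one endpoint on an odd track and one on an even track. Listing the odd tracks in increasing order gives the positions from left to right, and listing the even tracks in increasing order gives the values from top to bottom. Thus the pairs of levels $\{2j-1,2j\}$ follow one another from left to right, and the pairs $\{2j,2j+1\}$ from top to bottom. We call a permutation with such an assignment of levels a \textit{staircase}. It carries the same information as the array.

Write $p\prec q$ if the point $p$ is below and to the left of $q$. This happens in exactly three cases:
\begin{itemize}
\item $p$ and $q$ have the same even level and $p\subset q$;
\item $p$ and $q$ have the same odd level and $q\subset p$;
\item $p$ has even level, $q$ has an adjacent level, and the arc of higher level ends before the other begins.
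\end{itemize}

\begin{example}
Let $d=2$. Take the arcs $[1,6],[2,3]$ of level 2 and $[4,9],[7,8]$ of level 1. The permutation is $1324$, and $[1,6],[4,9]$ is a 2-crossing on track 1. Replacing $[4,9]$ by $[0,9]$ gives an admissible diagram, with permutation $3124$.
\end{example}

We first compare admissibility with avoidance.

\begin{lemma}\label{lem:avoid}
The permutation of an admissible closed diagram avoids $\pi$. Hence the admissible closed arrays with $n$ arcs on $k$ given levels have total weight at most $(n+1)^k$.
\end{lemma}
\begin{proof}
Suppose that $a\prec q_1,\ldots,q_d\prec e$, where the $q_i$ are pairwise incomparable. If $a$ has odd level or $e$ has even level, then all these arcs have the same level and the $q_i$ contain a common arc. No two of them are nested, so they form a $d$-crossing.

Otherwise $a$ and $e$ have adjacent levels. Rename them $b_0$ and $c_0$, with $b_0$ of higher level. Each $q_i$ has the level of one of these two arcs and contains that arc, so any two $q_i$ of equal level cross. If $b\supset b_0$ and $c\supset c_0$ are two of the $q_i$ of different levels, the description of $\prec$ gives $r(b_0)<l(c)<r(b)<l(c_0)$. Hence $l(b)<l(c)<r(b)<r(c)$, and the $q_i$ again form a $d$-crossing.

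For the last claim, a closed array is determined by its permutation and the sizes of its levels. Each one with $n$ arcs has weight $\mu^{-n}$.
\end{proof}

\begin{lemma}\label{lem:tight}
Suppose that a staircase avoids $\pi$, that its even levels avoid $1\oplus\delta_d$, and that its odd levels avoid $\delta_d\oplus1$. Then it comes from an admissible closed diagram.
\end{lemma}
\begin{proof}
The order within each track is given, and we must interleave the tracks. First consider one level. Put its left endpoint $s$ before its right endpoint $t$ exactly when some arc $e$ of that level has $s\leq l(e)$ and $r(e)\leq t$ on the respective tracks. This relation is monotone in $s$ and $t$, so it defines a linear order on the sites of the level, in which $l(p)$ precedes $r(p)$.

Next order the sites of levels $i$ and $i+1$ together, starting from track $i$. Insert each right endpoint of level $i$ directly after the last left endpoint that precedes it in its own level. Insert each left endpoint of level $i+1$ directly before the first right endpoint that follows it in its own level. Sites inserted next to the same site keep their order. The orders for consecutive values of $i$ agree on their common level, so they extend, one after another, to an order on all sites.

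Suppose that the resulting diagram has a $d$-crossing $p_1,\ldots,p_d$ within one level. As $l(p_d)$ precedes $r(p_1)$, some arc $e$ of that level has $l(p_d)\leq l(e)$ and $r(e)\leq r(p_1)$. It lies strictly inside every $p_j$, which gives the pattern excluded from that level.

Suppose instead that a $d$-crossing consists of arcs $b_1,\ldots,b_j$ of level $i+1$ followed by arcs $c_1,\ldots,c_{d-j}$ of level $i$. The site $l(b_j)$ was inserted directly before a right endpoint $t$ of level $i+1$, and $l(b_j)<l(c_1)$ forces $t<l(c_1)$. So some arc $b_0$ of level $i+1$ has $l(b_j)\leq l(b_0)$ and $r(b_0)<l(c_1)$. It lies strictly inside $b_1,\ldots,b_j$. In the same way, $r(b_j)<r(c_1)$ yields an arc $c_0$ of level $i$ strictly inside $c_1,\ldots,c_{d-j}$, with $r(b_j)<l(c_0)$. The crossing together with $b_0$ and $c_0$ is a copy of $\pi$.
\end{proof}

Call a nonempty permutation \textit{indecomposable} if it is not a skew sum of two nonempty permutations. We turn each indecomposable avoider into a staircase, by a variant of the greedy procedure of \cite{BBEP}. Level 1 consists of the highest point. For odd $i$, level $i+1$ consists of the unused points to the left of some point of level $i$. For even $i$, it consists of the unused points above some point of level $i$.

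By induction, levels $1,\ldots,i$ together are the highest points when $i$ is odd and the leftmost points when $i$ is even. If a level is empty, the points used so far form a skew summand, so all points have been used. The number of nonempty levels is the \textit{height}. An even level lies below and to the left of the rightmost point of the previous level. An odd level other than the first lies above and to the right of the lowest point of the previous level. So Lemma~\ref{lem:tight} applies. In the resulting array, track 0 has one site, and every other nonempty track ends with a left endpoint.

\begin{lemma}\label{lem:height}
Let $E_k$ be the sum of $\mu^{-|w|}$ over the indecomposable avoiders $w$ of height $k$. Then $E_k\leq(1+y^2)^{-(k-1)/2}$ and $\sum_kE_k\leq1-y^4$.
\end{lemma}
\begin{proof}
We use the Kraft--McMillan argument. Call a set of admissible closed arrays on finitely many levels a \textit{code} if, for every $N$, a sequence of $N$ members can be recovered from its concatenation. A code $\mathcal C$ has weight at most 1. Indeed, we may assume it is finite, and then $\wt(\mathcal C)^N$ is bounded by a polynomial in $N$ by Lemma~\ref{lem:avoid}.

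Define the \textit{head} of a closed array on positive levels as the smallest union of initial segments of tracks that contains the first site of track 0 and contains $l(p)$ whenever it contains $r(p)$. If a concatenation begins with the array $U$ of an indecomposable avoider, its head is $U$, by induction on the track. If it begins with two nested arcs of level 1, its head contains only one endpoint of the outer arc. So this pair of arcs and the indecomposable avoiders of height at most $k$ form a code. Letting $k\to\infty$ gives the second bound.

For the first, take two indecomposable avoiders $U,U'$ of height $k$ and a set $S\subseteq\{2,\ldots,k\}$. Surround the concatenation $UU'$ by nested arcs, one of level $i$ for each $i\in S$. The new arcs cross nothing, so the result is admissible. If a concatenation begins with it, the head consists of $U$ and the left endpoints of the new arcs. This identifies the new arcs, and after deleting them we read off $U$ and then $U'$. So these arrays form a code, and $E_k^2(1+y^2)^{k-1}\leq1$.
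\end{proof}

We come to the two central statements of this section. Let $D$ be an admissible closed diagram and let $s$ be a real number that is not a site. Call an arc \textit{long} if it contains $s$. Color each long arc by the largest $j$ such that it is the last arc of a $j$-crossing of long arcs of its own level; this is the familiar coloring of a permutation by longest increasing subsequences. The diagram $D^-$ consists of the arcs ending before $s$, together with a mark at the left endpoint of each long arc. The mark keeps the track of that endpoint and takes the color of the arc. Define $D^+$ likewise to the right of $s$.

\begin{proposition}\label{prop:cut}
The diagrams $D^-$ and $D^+$ are admissible, and their arrays determine the array of $D$.
\end{proposition}

\begin{proposition}\label{prop:total}
The admissible arrays whose sites lie on $k$ given consecutive tracks have total weight at most $\mu^{k+1}$.
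\end{proposition}

The point of Proposition~\ref{prop:total} is that it places no condition on the numbers of marks.

\begin{proof}[Proof of Proposition~\ref{prop:cut}]
Long arcs of equal level and color are nested, so there is only one way to rejoin the marks. This proves the second claim.

Let $p_1,\ldots,p_m$ be long arcs of one level, with increasing left endpoints and strictly increasing colors. Put $q_m=p_m$. For $u=m-1,\ldots,1$, let $q_u$ be the last arc to begin before $q_{u+1}$, among the long arcs with the level and color of $p_u$. Then $l(q_u)\geq l(p_u)$. Since $q_{u+1}$ has a larger color, some long arc of that level and color both begins and ends before $q_{u+1}$ does. The arc $q_u$ is contained in it, so $r(q_u)<r(q_{u+1})$. Thus $q_1,\ldots,q_m$ is an $m$-crossing whose left endpoints lie in $[l(p_1),l(p_m)]$.

If $l(p_1),\ldots,l(p_m)$ are marks of track $i$ in the window of a $j$-crossing of $D^-$ on track $i$, then that crossing followed by $q_1,\ldots,q_m$ is a $(j+m)$-crossing of $D$. Hence $j+m<d$, and $D^-$ is admissible.

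For $D^+$, suppose that the right endpoints of $p_1,\ldots,p_m$ increase, and let $q_u$ be the last arc of the appropriate level and color to end before $q_{u+1}$. It contains an arc that begins before $q_{u+1}$, so we get an $m$-crossing whose right endpoints lie in $[r(p_1),r(p_m)]$. Marks of track $i$ now come from level $i+1$, and this crossing can be placed in front of the $j$-crossing.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:total}]
We may take the tracks to be $1,\ldots,k$. Fix a finite set of such arrays, of weight $Z$, and an admissible diagram for each. Give a mark of color $a$ on track $i$ the \textit{type} $t=(d-1)(i-1)+a$, so that $1\leq t\leq T:=(d-1)k$.

Consider $m$-tuples from our set, weighted by the product of the weights. The vector counting their marks of each type takes $O(m^T)$ values. So for some vector $(h_t)$, the set $\mathcal X$ of tuples with exactly $h_t$ marks of each type $t$ has weight at least $Z^m/O(m^T)$. It suffices to prove $\wt(\mathcal X)\leq\mu^{m(k+1)}$ and then let $m\to\infty$.

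Choose $X_1,\ldots,X_N,Y_1,\ldots,Y_N\in\mathcal X$. For $N<j\leq N+T$, let $X_j$ be a fixed diagram with no arcs and with $h_t$ marks of each type $t\geq j-N$. For $1-T\leq j\leq0$, let $Y_j$ be a fixed diagram with no arcs and with $h_t$ marks of each type $t\geq1-j$. Call these extra diagrams, and the members of the tuples, \textit{pieces}. Lay the pieces out from left to right in the order
\[X_1,X_2,\ldots,X_{N+T},\ Y_N,Y_{N-1},\ldots,Y_{1-T}.\]
In the $Y_j$, decrease all levels and tracks by one, but let the marks keep their types. After every piece put a \textit{separator}, which consists of disjoint arcs of levels $k,k-1,\ldots,0$ in this order.

Type $t$ occurs $h_t$ times in each of $X_1,\ldots,X_{N+t}$ and in each of $Y_N,\ldots,Y_{1-t}$. Join these marks by nested arcs, which we call \textit{long} and of type $t$. They go from $X_j$ to $Y_{j-t}$, and their level is the original track of the marks. We now have a closed diagram.

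\textit{It is admissible.} Let $p$ and $q$ be long arcs of types $t$ and $t'$, beginning in $X_j$ and $X_{j'}$, with $l(p)<l(q)$. If $t'<t$, then $j'-t'>j-t$, so $q$ ends before $p$. If $t'=t$, the two arcs are nested by construction. So types strictly increase along the long arcs of any crossing. Levels weakly decrease along a crossing, and therefore its long arcs all have one level $i$ and have strictly increasing colors.

A $d$-crossing must then contain some arcs that are not long. Separator arcs cross nothing, so these arcs form a $j$-crossing inside one piece. If the piece belongs to some $X_u$, the long arcs come last. The $j$-crossing is then on track $i$, and its window contains the left endpoints of the $d-j$ long arcs. If the piece belongs to some $Y_u$, the long arcs come first. The $j$-crossing is then on track $i-1$, and its window contains their right endpoints. Either case contradicts the admissibility of the piece.

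\textit{Its array determines the tuples.} The sites on track $-1$ identify the separator arcs of level 0. The site just before the left endpoint of a separator arc of level $i<k$, on its track, is the right endpoint of the separator arc of level $i+1$. So we find all separators, and they tell us to which piece each site belongs. The long arcs are those joining different pieces, and one that goes from $X_j$ to $Y_{j'}$ has type $j-j'$.

A separator has weight $\mu^{-(k+1)}$. The arrays constructed thus have total weight $\bigl(\wt(\mathcal X)\mu^{-m(k+1)}\bigr)^{2N}$ times a positive factor independent of $N$. They have $O(N)$ arcs, on levels $0,\ldots,k$, so Lemma~\ref{lem:avoid} bounds this weight by a polynomial in $N$. Letting $N\to\infty$ gives the required inequality.
\end{proof}

\section{Finishing the proof}\label{sec:proof}
The numbers of marks in $D^+$ dictate those in $D^-$. The next lemma measures what this costs.

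\begin{lemma}\label{lem:anti}
The admissible arrays on $k$ given consecutive tracks that have exactly $g_i$ marks on the $i$th track, for every $i$, have total weight at most $C^k\prod_i(1+g_i)^{-1/2}$.
\end{lemma}
\begin{proof}
Call an array \textit{reduced} if no two consecutive sites of a track are marks of the same color. Every array arises from a unique reduced array by replacing each mark with a nonempty run of copies. It is admissible if and only if the reduced array is, since the copies can be placed arbitrarily close together.

Fix a reduced array, and suppose that it has $v\geq1$ marks on some track. The replacements on that track multiply its weight by $(1-y)^{-v}$ in total. Those that leave exactly $g$ marks account for the fraction
\[\binom{g-1}{v-1}y^{g-v}(1-y)^v\leq C(1+g)^{-1/2},\]
by the usual bound on binomial probabilities. A track with $v=0$ forces $g=0$. Multiply over the tracks, sum over the reduced arrays, and apply Proposition~\ref{prop:total}.
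\end{proof}

It remains to find a cut at which $\prod_i(1+g_i)$ is large. Let $n$ be large, let $k\leq(\log n)^2$, and put
\[H=\lfloor\sqrt{\log n}\rfloor,\qquad V=\lceil(\log n)^3\rceil,\qquad Q=\lceil8\mu\rceil.\]
Let $\mathcal W$ be the set of admissible closed arrays with $n$ arcs on levels $1,\ldots,k$, and fix an admissible diagram for each. Call a subset of $\mathcal W$ \textit{negligible} if its weight is at most $e^{-cV}$.

\begin{lemma}\label{lem:dense}
Outside a negligible set, the following hold for every $i$ and every real interval.
\begin{enumerate}
\item If the interval contains $QV$ left endpoints of level $i$, it contains at least $V$ right endpoints of level $i+1$.
\item If it contains $QV$ right endpoints of level $i$, it contains at least $V$ left endpoints of level $i$.
\end{enumerate}
\end{lemma}
\begin{proof}
For each exceptional diagram, fix an interval with $QV$ sites of the first kind and fewer than $V$ sites of the second kind. Choose $V$ of the former. Directly after each, insert a tiny arc, of level $i+1$ in case (1) and of level $i$ in case (2). Tiny arcs cross nothing, so the result is admissible.

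In the new array, the inserted sites of the second kind lie among $2V$ consecutive sites of that kind. So the inserted arcs can be specified in at most $2(n+V)4^V$ ways. Deleting them recovers the old array. They also reveal the chosen sites, since on its track each chosen site directly precedes the right endpoint of an inserted arc. By Proposition~\ref{prop:total}, the weight $w$ of the exceptional set satisfies
\[w\binom{QV}{V}\mu^{-V}\leq2(n+V)4^V\mu^{k+3}.\]
Since $\binom{QV}V\geq(8\mu)^V$, we get $w\leq2(n+V)2^{-V}\mu^{k+3}$.
\end{proof}

\begin{lemma}\label{lem:maximal}
Outside a negligible set, the following holds for every $i$ and every non-site $s$ that lies in at most $H$ arcs of level $i$. Among the arcs of levels $i$ and $i+1$ that end before $s$, fewer than $2V$ are maximal under inclusion.
\end{lemma}
\begin{proof}
Suppose that this fails for $i$ and $s$. Cut at $s$, and let $U$ be $D^-$ with the marks of track $i$ deleted. Call a point \textit{free} if it lies in no window of a $(d-1)$-crossing of $U$ on track $i$.

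If $p$ is a maximal arc of level $i+1$, then a point just after $r(p)$ is free. Indeed, the arcs of a crossing whose window contained it would all begin after $l(p)$, by maximality, and putting $p$ in front of them would give a $d$-crossing. Similarly, if $p$ is a maximal arc of level $i$, then a point just before $l(p)$ is free.

At least $V$ maximal arcs have the same level, so there are free points in $V$ different gaps between the sites of track $i$, counting the two outer gaps. At each of them we can place any number of marks of color 1 on track $i$ and stay admissible. This multiplies the weight by $(1-y)^{-V}$ in total, and $U$ is recovered by deleting those marks. By Proposition~\ref{prop:total}, for each $i$ the possible arrays $U$ have total weight at most $(1-y)^V\mu^{k+2}$.

Each $U$ comes from $n^{O(H)}$ arrays $D^-$, none of them heavier than $U$. The possible arrays $D^+$ have total weight at most $\mu^{k+2}$. By Proposition~\ref{prop:cut}, the exceptional set has weight at most $(k+1)n^{O(H)}(1-y)^V\mu^{2k+4}$, which is negligible.
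\end{proof}

\begin{lemma}\label{lem:closed}
We have $\wt(\mathcal W)\leq C^kn^{-c\log\log n}$.
\end{lemma}
\begin{proof}
Consider a diagram $D$ that satisfies the conclusions of Lemmas~\ref{lem:dense} and~\ref{lem:maximal}. The endpoints of levels $i$ and $i+1$ divide the line into open intervals, which we call \textit{$i$-stretches}. An $i$-stretch is \textit{shallow} if it is covered by at most $H$ arcs of these two levels.

Put $R=4V+2$. We claim that at most $(H+1)!\,R^{H+1}=n^{o(1)}$ of the $i$-stretches are shallow. Suppose otherwise. For each shallow stretch, take the set of arcs of levels $i$ and $i+1$ covering it, and pad it to size $H+1$ with elements used in no other set. The sunflower lemma \cite{ER} says that among more than $(H+1)!\,(R-1)^{H+1}$ sets of size $H+1$, there are $R$ whose pairwise intersections all coincide. We obtain points $s_1<\cdots<s_R$ in different shallow stretches such that each arc of the two levels contains all of them or at most one.

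For $j\leq R-2$, some arc of these levels has an endpoint in $(s_j,s_{j+1})$, and this arc ends before $s_R$. It lies in an arc that is maximal among those ending before $s_R$. Such a maximal arc contains at most one of our points, so it meets at most two of the intervals $(s_j,s_{j+1})$. Hence there are at least $(R-2)/2=2V$ maximal arcs. This contradicts Lemma~\ref{lem:maximal} at $s_R$ and proves the claim.

Now suppose that an interval contains $M$ sites of the first kind and $M'$ of the second kind, in either part of Lemma~\ref{lem:dense}. Splitting the interval gives $M\leq Q(M'+V)$, and so $M+2V\leq Q(M'+2V)$. By iteration, an interval with no left endpoint of level $i_0+j$ contains at most $2VQ^{2j}$ left endpoints of level $i_0$.

Choose a level $i_0$ with at least $n/k$ arcs, and put $J=2\lfloor\frac18\log_Qn\rfloor$. For $i_0\leq i<i_0+J$, an $i$-stretch contains at most $2V\sqrt n$ left endpoints of level $i_0$. Take one point just after each left endpoint of level $i_0$. At most $Jn^{o(1)}(2V\sqrt n+1)<n/k$ of these points lie in a shallow $i$-stretch for some $i$ in this range, so one of them, $s$, lies in none. Let $g_i$ be the number of arcs of level $i$ containing $s$. Then $g_i+g_{i+1}>H$ throughout the range, and therefore
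\[\prod_i(1+g_i)\geq H^{J/2}\geq n^{c\log\log n}.\]

Cut $D$ at $s$. There are $g_i$ marks on track $i-1$ of $D^+$ and on track $i$ of $D^-$. For a given array $D^+$, Lemma~\ref{lem:anti} bounds the weight of the possible arrays $D^-$ by $C^kH^{-J/4}$. Sum over $D^+$ using Proposition~\ref{prop:total}, apply Proposition~\ref{prop:cut}, and add the two negligible sets.
\end{proof}

The passage from asymptotics to recurrences is standard. Garrabrant and Pak use the same theory in \cite{GP2}.

\begin{lemma}\label{lem:G}
Let $a_n$ be nonnegative integers with $a_n^{1/n}\to\lambda\in(0,\infty)$. If $a_n=O(\lambda^nn^{-K})$ for every $K$, then $(a_n)$ is not P-recursive.
\end{lemma}
\begin{proof}
Otherwise $f(z)=\sum a_nz^n$ satisfies a linear differential equation with polynomial coefficients. It has integer coefficients and positive radius of convergence, so it is a $G$-function. By the theorem of Andr\'e, Chudnovsky and Katz (see \cite{And,FR}), the minimal equation of a $G$-function has only regular singular points, with rational exponents. Hence, for small $u>0$, there is a convergent expansion
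\[f(1/\lambda-u)=\sum c_{a,b}\,u^a(\log u)^b.\]
Here the exponents $a$ are rationals that are bounded below and have bounded denominators, and $b$ takes finitely many nonnegative integer values.

Suppose that some nonzero term is not a nonnegative integer power of $u$. Choose one with $a$ least, and then with $b$ greatest. It makes a derivative of $f$ unbounded as $u\to0$, whereas our hypothesis bounds every derivative on $[0,1/\lambda)$. So $f$ is analytic at $1/\lambda$, contrary to Pringsheim's theorem.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
First let $\pi=1\oplus\delta_d\oplus1$, and let $f_n$ be $\mu^{-n}$ times the number of indecomposable avoiders of length $n$. Lemmas~\ref{lem:height} and~\ref{lem:closed} give
\[f_n\leq C(1+y^2)^{-k/2}+C^kn^{-c\log\log n}\qquad(k\leq(\log n)^2).\]
Taking $k=\lfloor\varepsilon\log n\log\log n\rfloor$ with $\varepsilon$ small, we obtain $f_n\leq n^{-c\log\log n}$ for large $n$. Also $\theta=\sum_nf_n<1$, by Lemma~\ref{lem:height}. An avoider of length $n$ is a skew sum of $j$ indecomposable ones, and either $j>\sqrt n$ or one of them has length at least $\sqrt n$. Therefore
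\[\mu^{-n}|S_n(\pi)|\leq\sum_{j>\sqrt n}\theta^j+\Bigl(\sum_{j\geq1}j\theta^{j-1}\Bigr)\max_{m\geq\sqrt n}f_m,\]
which proves \eqref{eq:main} for this pattern.

To add $\alpha$ and $\beta$, it suffices to show the following for nonempty $\sigma$ and $\tau$: if \eqref{eq:main} holds for $\sigma\oplus1$ or for $1\oplus\tau$, then it holds for $\sigma\oplus1\oplus\tau$. Put $u=\sqrt{L(\sigma\oplus1)}$ and $v=\sqrt{L(1\oplus\tau)}$, both at least 1. B\'ona \cite{Bona07} proved (see also \cite{APV}) that
\begin{equation}\label{eq:bona}
L(\sigma\oplus1\oplus\tau)=(u+v)^2.
\end{equation}
In an avoider of $\sigma\oplus1\oplus\tau$, the points that do not end a copy of $\sigma\oplus1$ avoid $\sigma\oplus1$, and the remaining points avoid $1\oplus\tau$. Hence
\[|S_n(\sigma\oplus1\oplus\tau)|\leq\sum_j\binom nj^2|S_j(\sigma\oplus1)|\,|S_{n-j}(1\oplus\tau)|.\]
By Fekete's lemma, the $j$th term is at most $\bigl(\binom nju^jv^{n-j}\bigr)^2$. The terms with $\min(j,n-j)<\sqrt n$ are thus exponentially small compared with $(u+v)^{2n}$. In every other term the hypothesis saves a factor $n^{-c\log\log n}$. This proves \eqref{eq:main} in general, and Lemma~\ref{lem:G} completes the proof.
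\end{proof}

\section{Signed permutations}\label{sec:signed}
We regard signed permutations as permutations of length $2n$ fixed by the half-turn, which we denote by a bar. Both patterns in Theorem~\ref{thm:signed} are indecomposable and fixed by the half-turn. So $w\mapsto w\ominus\bar w$ shows that $|S_n(\pi)|\leq|B_n(\pi)|$ in both cases.

\begin{proof}[Proof of Theorem~\ref{thm:signed}(1)]
Let $w\in B_n(\pi)$. If its lower left quadrant is empty, then $w$ is determined by its lower half, which leaves at most $\mu^n$ possibilities. Otherwise let $p$ be the leftmost point of that quadrant. Let level 2 consist of the points of the lower half in the columns from $p$ to $\bar p$. They lie below and to the left of $\bar p$. Define levels $3,4,\ldots$ within the lower half by the rule of Section~\ref{sec:arcs}, and let level $3-i$ be the image of level $i$ under the half-turn.

Let $k\geq2$ be least such that level $k$ has at most $\sqrt n$ points, so that $k\leq\sqrt n+2$. Levels $3-k,\ldots,k$ form a symmetric staircase $w'$, say with $2n'$ points, and it satisfies the hypotheses of Lemma~\ref{lem:tight}. Let $w''$ be the permutation formed by the points of the lower half outside levels $2,\ldots,k-1$. Its length is at most $n-n'+\sqrt n$. Level $k$ consists of its leftmost or its highest points, according to the parity of $k$, so $k$, $w'$ and $w''$ determine $w$. It is therefore enough to show that there are at most $\mu^{n'+2k}$ choices of $w'$.

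The half-turn induces an involution $\phi$ on the sites of $w'$. It maps track $i$ to track $2-i$ in reverse order, and it exchanges left and right endpoints. The orders on pairs of adjacent levels built in Lemma~\ref{lem:tight} are reversed by $\phi$. So if real coordinates $x(s)$ realize these orders, then so do the coordinates $x(s)-x(\phi(s))$, which are distinct and nonzero for generic $x$. This gives an admissible diagram $D$ of $w'$ that is symmetric about 0.

Cut $D$ at 0. Color the long arcs of levels $i\geq2$ as before. If such an arc has color $a$, give its mirror image color $d-a$. Then $D^+$ is the mirror image of $D^-$ with the colors reversed. Long arcs of equal level and color are still nested, so the array of $D^-$ determines $w'$.

The proof of Proposition~\ref{prop:cut} verifies the condition on marks for the tracks $i\geq2$ of $D^-$ and the tracks $i\geq1$ of $D^+$. The latter are the mirror images of the remaining tracks of $D^-$, so $D^-$ is admissible. It has $2n'$ sites on $2k-1$ consecutive tracks. By Proposition~\ref{prop:total}, there are at most $\mu^{n'+2k}$ such arrays.
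\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:signed}(2)]
Put $\sigma=1\oplus\delta_d$, so that $\pi=\sigma\oplus1\oplus\bar\sigma$, and let $\mu=L(\sigma\oplus1)$. By \eqref{eq:bona}, $L(\pi)=4\mu$.

Let $w\in B_n(\pi)$. If both $p$ and $\bar p$ ended a copy of $\sigma\oplus1$, then $p$ would also begin a copy of $1\oplus\bar\sigma$, and $w$ would contain $\pi$. So from each pair $\{p,\bar p\}$ we can choose a point that ends no copy of $\sigma\oplus1$. The $n$ chosen points avoid $\sigma\oplus1$, and there are $2^n$ possibilities each for their set of positions and their set of values. By Theorem~\ref{thm:main},
\[|S_n(\pi)|\leq|B_n(\pi)|\leq4^n|S_n(\sigma\oplus1)|\leq L(\pi)^nn^{-c\log\log n}.\]
Now apply Lemma~\ref{lem:G}.
\end{proof}

\section{Open questions}\label{sec:open}
The first question is the true size of $|S_n(1\oplus\delta_d\oplus1)|/\mu^n$. Our argument gains an unbounded factor from each of about $\log n$ levels. It does not exclude the possibility that a typical avoider has only that many levels, with geometrically varying sizes. Suppose one could show that admissible closed arrays on $k$ levels have growth rate at most $\mu-k^{-C}$ for large $k$. Then Lemma~\ref{lem:height} suggests a route to a stretched exponential bound of the kind predicted in \cite{CGZ}.

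The second question concerns the remaining layered patterns.

\begin{conjecture}
For a layered pattern $\pi$, the sequence $|S_n(\pi)|$ is P-recursive if and only if every interior layer of $\pi$ has size one.
\end{conjecture}

Theorem~\ref{thm:main} and \eqref{eq:bwx} prove this whenever some interior layer of size at least two is adjacent to no other such layer. The smallest case that they leave open is $132546$. There the arcs through a cut need not split into a bounded number of nested families, so our coloring is not available.

Finally, is $|B_n(1324)|$ P-recursive? We expect that it is not, in contrast with $|B_n(1234)|=|B_n(2143)|$. Theorem~\ref{thm:signed}(1) identifies its growth rate, but the cut used there is forced by the symmetry and need not meet many arcs.

\end{document}
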